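\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\Cx}{\mathbf C}
\newcommand{\Ex}{\mathbf E}
\newcommand{\Bd}{\mathbf B}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\vpot}{\mathcal V_{\rm pot}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\sc High-contrast random resistor networks:\\ absence of spectral gaps and Lifshitz tails}
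\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We analyse the effective conductivity $\sigma(h)$ of the lattice $\Z^d$, $d\ge2$, whose edges independently have conductance $1$ with probability $p$ and conductance $h$ otherwise. We show that the spectral measure in its Stieltjes representation has no gaps, for any $p\in(0,1)$. For every $p\ne p_c$, we prove that the mass of this measure within distance $\lambda$ of the endpoint corresponding to $h=0$ lies between $\exp(-C\lambda^{-1/2})$ and $\exp(-c\lambda^{-1/2})$. This establishes, in all dimensions and on both sides of the percolation threshold, the Lifshitz tail predicted for the square lattice by Hesselbo and Jonckheere--Luck. It follows that $\sigma$ is smooth but not analytic at infinite contrast: its Taylor coefficients grow like $(k!)^2$, up to exponential factors.
\end{abstract}

\tableofcontents

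\section{Introduction}

The effective conductivity of a two-component medium is an analytic function of the ratio of the conductivities of its components. The geometry enters this function through a single positive measure on $[0,1]$. This structure was found by Bergman \cite{Bergman} and Milton \cite{Milton}, and was put on a rigorous footing by Golden--Papanicolaou \cite{GP} (for stationary random media) and Bruno--Golden \cite{BG} (for lattices). The moments of the measure yield bounds on effective properties, its support is the set of resonances of the composite, and its behaviour near the endpoints governs the regime of high contrast.

We are concerned with the basic model of the subject, the binary random resistor network. Each edge of $\Z^d$ is open with probability $p$ and closed otherwise, independently of the others. Open edges form the ``stiff'' component and have conductance $1$, while closed edges form the ``soft'' component and have conductance $h>0$. The representation in question reads
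\begin{equation}\label{rep}
\sigma(h)=p+(1-p)h-(1-h)^2\int_{[0,1]}\frac{d\mu(\lambda)}{\lambda+h(1-\lambda)},
\end{equation}
where $\mu$ depends only on $p$ and $d$. In particular, $\sigma$ is analytic at $h=0$ exactly when $\mu$ has a gap at $\lambda=0$.

Two pictures of $\mu$ coexist in the literature. Bruno \cite{Bruno} proved that a gap is present for continuum composites with uniformly separated inclusions. For percolation models, a gap that closes as $p$ approaches the threshold $p_c$ serves as a working hypothesis in the Lee--Yang approach of Golden \cite{Golden} and Murphy--Golden \cite{MG}. On the other hand, Clerc, Giraud, Laugier and Luck \cite{CGLL} argued in 1990 that rare configurations should produce an exponentially small tail reaching the endpoint. Hesselbo proposed that on the square lattice, at least at small concentrations, the dominant configurations are long ``hairpins''. This leads to a tail of the form $\exp(-C\lambda^{-1/2})$, see Jonckheere--Luck \cite[Section 2.9]{JL}. These arguments are heuristic. To our knowledge neither side of the estimate has been proved for any $p\neq p_c$, nor has it been decided whether $\sigma$ is analytic at $h=0$.

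In this paper we settle these questions for all $d\ge 2$. We prove that $\supp\mu=[0,1]$ for every $p\in(0,1)$, and that for every $p\ne p_c$ and all small $\lambda$
\begin{equation}\label{tail}
\exp\bigl(-C\lambda^{-1/2}\bigr)\le\mu([0,\lambda])\le\exp\bigl(-c\lambda^{-1/2}\bigr).
\end{equation}
The exponent does not depend on the dimension, unlike the exponent $d/2$ familiar from random Schr\"odinger operators. We do not identify a sharp constant in \eqref{tail}.

Our starting point is the work of Cherdantsev, Cherednichenko and Vel\v ci\'c \cite{CCV} on a different spectral problem, that of elliptic operators with random soft inclusions under the double porosity scaling. They show that the gaps of the homogenised operator are invaded by spectrum carried by large non-typical regions. They produce this spectrum by means of quasimodes in cubes with a prescribed arrangement of inclusions, and they bound it by splitting a function into an extension from the stiff component and a remainder living on the soft one. We take both halves of this scheme from \cite{CCV}. However, in that work the additional spectrum is not seen by the homogenised problem, whereas $\mu$ is itself a homogenised quantity: it is the spectral measure of one particular vector. We therefore have to show that a rare resonator is excited by the field of the surrounding random medium. We have no formula for this field, and we use analyticity in the spectral parameter instead.

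Let us compare \eqref{tail} with the closest rigorous result. Kirsch and M\"uller \cite{KM} found the exponent $1/2$ for the integrated density of states of the graph Laplacian on subcritical percolation clusters. There, too, it comes from long open paths. Their operator is a direct sum over finite clusters, so it suffices to count eigenvalues. In our problem all clusters interact through long-range dipolar fields, the eigenvalues carry weights, and the tail persists in the supercritical phase.

The paper is organised as follows. Section \ref{s:prelim} sets up the problem and establishes an extension property for all $p\ne p_c$. In Section \ref{s:field} we describe how the local field responds when a pattern is prescribed on a finite set of edges. Section \ref{s:main} contains the three main results and their proofs: the absence of gaps (Theorem \ref{th:supp}), the upper bound (Theorem \ref{th:upper}) and the lower bound (Theorem \ref{th:lower}). In Section \ref{s:conseq} we deduce that $\sigma$ has a singularity of Griffiths type \cite{Griffiths} at $h=0$, and we find the rate of dielectric relaxation. A geometric construction and two facts about analytic functions are deferred to the appendices.

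\section{Notation index}

The main symbols are listed below according to where they first appear.

\begin{itemize}\setlength\itemsep{0em}
\item[] {\bf General notation:}
\item[--] $\|\cdot\|$ is the $\ell^2$-norm on vertices or edges, and $\|\cdot\|_\Omega$ is the norm of $L^2(\Omega)$;
\item[--] distances and diameters in $\Z^d$ refer to the maximum norm;
\item[--] $q:=\min\{p,1-p\}$, and $d_s:=\dist(s,[0,1])$ for $s\in\Cx$;
\item[--] $c,C$ are positive constants depending only on $d$ and $p$, unless stated otherwise.
\item[] {\bf Section \ref{s:prelim}:}
\item[--] $\cG$ is the space of square-summable gradients, and $\Pi$ is the projection onto it;
\item[--] $\vpot\subset\cH$ is the space of stationary potential fields, and $\Gamma$ is the projection onto it;
\item[--] $\cA$, $v$, $\mu$ are the operator of the problem, its source vector and their spectral measure;
\item[--] $F(s)$ is the local field, and $F(s;b)$ is its value on the edge $b$.
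\item[] {\bf Sections \ref{s:field} and \ref{s:main}:}
\item[--] $\omega^\eta$ is the configuration $\omega$ with the pattern $\eta$ planted in it;
\item[--] $\square$, $\gamma$, $\cK$ are a cube, a wire in it, and the rest of the cube;
\item[--] $j_y$ is the flux at a boundary vertex $y$, and $\nu_n$ is the resonance of a wire with $n$ vertices.
\end{itemize}

\section{Preliminaries and problem setting}\label{s:prelim}

\subsection{Probability framework}

Throughout, $d\ge2$ and $0<p<1$. Let $\Bd$ be the set of edges $b=(x,x+e_i)$ of $\Z^d$; we call $x$ the initial vertex of $b$. We equip $\Omega=\{0,1\}^{\Bd}$ with the product measure $P$ under which $\omega(b)=1$ (the edge is open) with probability $p$. The expectation is denoted by $\Ex$.

A \emph{field} is a complex function on $\Bd$. We set $\nabla u(b):=u(x+e_i)-u(x)$ and write $\nabla^*$ for the formal adjoint of $\nabla$. A field is a gradient if and only if its circulation around every plaquette (unit square) vanishes. Let $\cG$ be the space of gradients belonging to $\ell^2(\Bd)$, and let $\Pi$ be the orthogonal projection onto $\cG$. The Fourier transform shows that gradients of finitely supported functions are dense in $\cG$ and that $\|\Pi\one_b\|^2=1/d$.

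A random function or field is \emph{stationary} if it is covariant under translations of $\omega$. For a stationary field $X$ we put $\langle X\rangle:=\sum_{i=1}^d\Ex X((0,e_i))$. Let $\cH$ be the Hilbert space of stationary fields with $\|X\|_\cH^2:=\langle|X|^2\rangle<\infty$. We denote by $\vpot$ the closure in $\cH$ of the gradients of stationary square-integrable functions, and by $\Gamma$ the orthogonal projection onto $\vpot$. By ergodicity, $\vpot$ consists exactly of the zero-mean elements of $\cH$ that are gradients almost surely, see e.g.\ \cite{Biskup}.

We will use stationarity in the following form (mass transport). Suppose that $S$ runs over a covariant random family of finite sets, and that $X_S,Y_S\ge0$ are covariant functions on edges or vertices with $\sum X_S\le\sum Y_S$ for each $S$. Then the mean density of $\sum_SX_S$ does not exceed that of $\sum_SY_S$. This is seen by moving both masses to the lexicographically first element of $S$.

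\subsection{The extension property}

We rely on two standard facts about bond percolation.
\begin{itemize}
\item[(P1)] If $p<p_c$, the open cluster of the origin has at least $m$ vertices with probability at most $Ce^{-cm}$, see \cite[Theorem 6.75]{Grimmett}.
\item[(P2)] If $p>p_c$, there is almost surely exactly one infinite open cluster. Furthermore, the probability that the open subgraph induced on $\{1,\dots,9L\}^d$ has two components of diameter at least $L$ tends to zero as $L\to\infty$. See \cite[Theorem 8.1 and Section 7.4]{Grimmett} and \cite{AP}.
\end{itemize}
We also use the elementary Poincar\'e inequality on a connected graph with $m$ vertices,
\begin{equation}\label{poinc}
\sum|u-\bar u|^2\le m^2\sum|\nabla u|^2,
\end{equation}
where $\bar u$ is the average of $u$. The next result takes the place of the uniform extension theorem of \cite{CCV}, which fails for percolation.

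\begin{theorem}\label{th:ext}
Let $p\ne p_c$. There exist a stationary field $W$ with values in $\{1,2,\dots\}$ and a constant $C_{\rm ext}$ with the following properties.
\begin{enumerate}
\item The event $\{W(b)=m\}$ is determined by the edges within distance $Cm$ of $b$, and its probability is at most $Ce^{-cm}$.
\item For every $\Phi\in\vpot$ with $W\omega\Phi\in\cH$ there exists $\widetilde\Phi\in\vpot$ that coincides with $\Phi$ on the open edges and satisfies
$\|\widetilde\Phi\|_\cH\le C_{\rm ext}\|W\omega\Phi\|_\cH$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $\Phi=\nabla\phi$. The function $\phi$ is defined up to a constant, on which the fields constructed below do not depend.

\emph{Case $p<p_c$.} Let $W(b)$ be the number of vertices in the open cluster of the initial vertex of $b$. The first claim follows from (P1). Subtracting from $\phi$ its average over each open cluster, we obtain a stationary function $\widetilde\phi$. By \eqref{poinc} and mass transport, $\|\widetilde\phi(0)\|_\Omega\le\|W\omega\Phi\|_\cH$. Hence $\widetilde\Phi:=\nabla\widetilde\phi$ is as required, with $C_{\rm ext}=2\sqrt d$.

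\emph{Case $p>p_c$.} For an integer $L$, call a vertex \emph{large} if its open cluster has diameter at least $2L$. Clusters of smaller diameter are called small. An edge with initial vertex $x$ is \emph{regular} if
\begin{itemize}
\item every vertex within distance $2L$ of $x$ lies within distance $L$ of a large vertex, and
\item any two large vertices within distance $3L$ of $x$ are joined by an open path that stays within distance $5L$ of $x$.
\end{itemize}
A \emph{defect} is an edge that is neither open nor regular. Two defects are neighbours if they lie on a common plaquette, and $\cD$ will denote a connected component of the set of defects.

Tile $\Z^d$ by translates of $\{1,\dots,L\}^d$, and call such a block bad if it contains the initial vertex of an edge that is not regular. This event is determined by the edges within distance $6L$ of the block. A block is not bad if all blocks within distance $2L$ of it meet the infinite cluster and the open subgraph on its $4L$-neighbourhood has only one component of diameter at least $L$. By ergodicity and (P2), the probability $\epsilon_L$ that a block is bad tends to zero as $L\to\infty$. There are at most $C^m$ connected sets of $m$ blocks containing a given one (diagonal contacts allowed), and each contains $cm$ blocks with independent states, where $c,C$ do not depend on $L$. We fix $L$ so that $C\epsilon_L^{\,c}<1/2$. Then the size of the component $\cD$ containing a given edge has an exponential tail. Thus the first claim holds for
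\[
W(b):=1+\max\{|\cD|:\dist(b,\cD)\le6L\},\qquad\max\emptyset:=0.
\]

We construct $\widetilde\Phi$ in two steps. For a small cluster $\cC$, let $x_\cC$ be its lexicographically first vertex. Let $y_\cC$ be the first large vertex within distance $L$ of $x_\cC$, or $x_\cC$ itself if there is none. Put $\psi:=\phi-\phi(x_\cC)+\phi(y_\cC)$ on each small cluster, and $\psi:=\phi$ at the large vertices. Then $\nabla\psi=\Phi$ on the open edges. On a regular edge, $\nabla\psi$ is a signed sum of the values of $\Phi$ along at most three simple open paths within distance $5L$. Therefore, if $b$ is not a defect,
\begin{equation}\label{step1}
|\nabla\psi(b)|^2\le C\sum_{\dist(b',b)\le5L}\omega(b')|\Phi(b')|^2.
\end{equation}

Next, let $G_\cD$ be the graph formed by all plaquettes that have an edge in $\cD$. It has at most $C|\cD|$ vertices, and its only defects are those in $\cD$. Remove the edges of $\cD$ from $G_\cD$, and define $\psi_\cD$ by subtracting from $\psi$ its average over each component of the remaining graph. Set $\widetilde\Phi:=\nabla\psi_\cD$ on each $\cD$, and $\widetilde\Phi:=\nabla\psi$ on all other edges. Then $\widetilde\Phi=\nabla\psi_\cD$ on the whole of $G_\cD$. Every plaquette either has no defects or lies in some $G_\cD$, so $\widetilde\Phi$ is a gradient. By \eqref{poinc} and \eqref{step1},
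\[
\sum_{b\in\cD}|\widetilde\Phi(b)|^2\le C|\cD|^2\sum_{\dist(b',\cD)\le6L}\omega(b')|\Phi(b')|^2.
\]
Each edge is within distance $6L$ of a bounded number of components. Mass transport and \eqref{step1} now give $\|\widetilde\Phi\|_\cH\le C\|W\omega\Phi\|_\cH$.

It remains to check that $\widetilde\Phi$ has zero mean. Write $\Phi-\widetilde\Phi=\nabla z$. The function $z$ is constant on the infinite cluster, which contains $ke_i$ for infinitely many $k>0$. By the ergodic theorem, $\Ex\nabla z((0,e_i))=\lim_kz(ke_i)/k=0$ for each $i$.
\end{proof}

\subsection{Problem setting and the spectral representation}

Let $\xi$ be the field equal to $1$ on the edges parallel to $e_1$ and to $0$ on the others. The effective conductivity is
\[
\sigma(h):=\min_{\Phi\in\vpot}\bigl\langle(\omega+h(1-\omega))|\xi+\Phi|^2\bigr\rangle,\qquad h>0.
\]
Consider the self-adjoint operator $\cA:=\Gamma\omega\Gamma$ in $\vpot$ and its counterpart $\cA_\omega:=\Pi\omega\Pi$ in $\cG$. Both have spectrum in $[0,1]$. We define $\mu$ as the spectral measure of $\cA$ associated with the vector $v:=\Gamma(\omega\xi)$. For $s\in\Cx\setminus[0,1]$ the \emph{local field}
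\[
F(s):=\xi+(s-\cA)^{-1}v
\]
satisfies $\|F(s)\|_\cH\le1+d_s^{-1}$ and $\Gamma((\omega-s)F(s))=0$. The latter is Kirchhoff's law,
\begin{equation}\label{kirch}
\nabla^*\bigl((\omega-s)F(s)\bigr)=0\quad\text{almost surely}.
\end{equation}
For $h\neq1$ and $s=h/(h-1)$ the conductances equal $(1-h)(\omega-s)$, so $F(s)-\xi$ is the minimiser above. Consequently $\sigma(h)=h+(1-h)\langle\omega\xi F(s)\rangle$, which is \eqref{rep}.

The kernel of $\cA$ consists of the elements of $\vpot$ that vanish on the open edges. It is therefore orthogonal to $v$, and $\mu(\{0\})=0$. Interchanging open and closed edges replaces $p,\cA,v$ by $1-p,1-\cA,-v$. Hence every statement about the endpoint $0$ has a mirror image at the endpoint $1$.

\begin{remark}
The measure used in \cite{GP,BG} is the spectral measure $\mu_{\rm GP}$ of $\omega\Gamma\omega$ associated with $\omega\xi$. Comparing moments gives $d\mu=\lambda\,d\mu_{\rm GP}$. The results below therefore also hold for the restriction of $\mu_{\rm GP}$ to $(0,1]$.
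\end{remark}

\section{The local field in non-typical regions}\label{s:field}

A \emph{pattern} is an element $\eta\in\{0,1\}^\Lambda$, where $\Lambda\subset\Bd$ is finite. \emph{Planting} $\eta$ in $\omega$ produces the configuration $\omega^\eta$ that equals $\eta$ on $\Lambda$ and $\omega$ elsewhere. For a random variable $X$ we write $X^\eta(\omega):=X(\omega^\eta)$. The law of $\omega^\eta$ is $P$ conditioned on $\{\omega|_\Lambda=\eta\}$. Hence almost sure statements, such as \eqref{kirch}, remain valid after planting, and
\begin{equation}\label{cost}
\|X^\eta\|_\Omega\le q^{-|\Lambda|/2}\|X\|_\Omega.
\end{equation}
For the local field, the exponential factor in \eqref{cost} can be replaced by a polynomial one. This follows from a sensitivity formula of the kind used in quantitative homogenisation, cf.\ \cite{GO}.

\begin{lemma}\label{l:plant}
Let each of $\omega',\omega''$ be either $\omega$ or the result of planting a pattern in $\omega$, and let $F',F''$ be the corresponding local fields at a point $s\notin[0,1]$. Then almost surely
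\begin{equation}\label{sens}
F'-F''=(s-\cA_{\omega'})^{-1}\Pi\bigl((\omega'-\omega'')F''\bigr)\in\cG.
\end{equation}
In particular, for every pattern $\eta$ on $\Lambda$,
\begin{equation}\label{apriori}
\sum_{b\in\Lambda}\|F^\eta(s;b)\|_\Omega^2\le|\Lambda|\,(1+d_s^{-1})^4.
\end{equation}
\end{lemma}

\begin{proof}
We first show that if $X\in\cH$ and $X^\eta-X\in\ell^2(\Bd)$ almost surely, then
\begin{equation}\label{transfer}
(\Gamma X)^\eta-\Gamma X=\Pi(X^\eta-X).
\end{equation}
For $\epsilon>0$, the operator $\Gamma_\epsilon:=\nabla(\epsilon+\nabla^*\nabla)^{-1}\nabla^*$ acts in both $\cH$ and $\ell^2(\Bd)$ as the convolution with one and the same summable kernel. Hence $(\Gamma_\epsilon X)^\eta-\Gamma_\epsilon X=\Gamma_\epsilon(X^\eta-X)$. As $\epsilon\to0$, it converges strongly to $\Gamma$ and $\Pi$, respectively. On a fixed edge, the left-hand side converges in $L^2(\Omega)$ by \eqref{cost}, and the right-hand side converges almost surely. This proves \eqref{transfer}.

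For $|s|>1$ we have $F(s)=\sum_{k\ge0}s^{-k}Y_k$, where $Y_0=\xi$ and $Y_{k+1}=\Gamma(\omega Y_k)$. By \eqref{transfer} and induction, the differences $D_k:=Y_k^\eta-Y_k$ belong to $\cG$ and satisfy
\[
D_0=0,\qquad D_{k+1}=\cA_{\omega^\eta}D_k+\Pi\bigl((\omega^\eta-\omega)Y_k\bigr).
\]
The norm of $D_k$ in $L^2(\Omega;\cG)$ is thus at most $k|\Lambda|^{1/2}$. Summing the series gives \eqref{sens} for $\omega'=\omega^\eta$, $\omega''=\omega$ and $|s|>1$. On a fixed edge, both sides are analytic $L^2(\Omega)$-valued functions of $s\in\Cx\setminus[0,1]$, so the identity holds for all such $s$. It implies $\|F^\eta\|_{\ell^2(\Lambda)}\le(1+d_s^{-1})\|F\|_{\ell^2(\Lambda)}$, and \eqref{apriori} follows.

For a general pair we now know that $F'-F''\in\cG$. Subtracting the two equations \eqref{kirch} gives $\nabla^*((s-\omega')(F'-F''))=\nabla^*((\omega'-\omega'')F'')$, which is \eqref{sens}.
\end{proof}

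The following consequence says that a smooth spectral cut-off of $v$ cannot concentrate on an unlikely local event.

\begin{corollary}\label{c:rare}
Let $\chi\in C_0^\infty(\R)$, $0<\lambda\le1$ and $\Phi:=\chi(\cA/\lambda)v$. If an event $\mathcal S$ is determined by the edges of a finite set $\Lambda\ni b$, then
\[
\Ex\bigl[\one_{\mathcal S}|\Phi(b)|^2\bigr]\le C_\chi|\Lambda|\,\lambda^{-2}P(\mathcal S).
\]
\end{corollary}

\begin{proof}
Let $\widetilde\chi\in C_0^\infty(\Cx)$ be an extension of $\chi$ with $|\bar\partial\widetilde\chi(z)|\le C_\chi|\im z|^2$. The Helffer--Sj\"ostrand formula \cite[Section 2.2]{Davies} gives
\[
\Phi=-\frac\lambda\pi\int_{\Cx}\bar\partial\widetilde\chi(z)\,\bigl(F(\lambda z)-\xi\bigr)\,d^2z.
\]
By \eqref{cost}, planting commutes with the integral. Then \eqref{apriori} yields $\|\Phi^\eta(b)\|_\Omega^2\le C_\chi|\Lambda|\lambda^{-2}$ for every $\eta\in\{0,1\}^\Lambda$. Multiply by $P(\omega|_\Lambda=\eta)$ and sum over the patterns that make up $\mathcal S$.
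\end{proof}

\section{Support and tails of the spectral measure}\label{s:main}

\subsection{Main results}

\begin{theorem}\label{th:supp}
For all $d\ge2$ and $p\in(0,1)$ one has $\supp\mu=[0,1]$.
\end{theorem}

This is proved in Section \ref{ss:supp}. The next two theorems together give \eqref{tail}.

\begin{theorem}\label{th:upper}
If $p\ne p_c$, there exists $c>0$ such that $\mu([0,\lambda])\le\exp(-c\lambda^{-1/2})$ for all sufficiently small $\lambda>0$.
\end{theorem}

\begin{theorem}\label{th:lower}
There exists $C_d$, depending only on $d$, such that for every $p\in(0,1)$ and all sufficiently small $\lambda>0$
\[
\mu([0,\lambda])\ge\exp\bigl(-C_d\,|\log q|\,\lambda^{-1/2}\bigr).
\]
\end{theorem}

Theorem \ref{th:upper} is proved in Section \ref{ss:upper}. Theorem \ref{th:lower} is proved in Section \ref{ss:lower}, after the preparations of Section \ref{ss:wires}.

\begin{remark}
The restriction $p\ne p_c$ cannot be dropped from Theorem \ref{th:upper}. For $d=2$ and $p=1/2$, duality gives $\sigma(h)=\sqrt h$, see e.g.\ \cite{BG,CGLL}, and $\mu$ has a power-law tail.
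\end{remark}

\subsection{Proof of Theorem \ref{th:supp}}\label{ss:supp}

Suppose that $\mu(I)=0$ for a non-empty open interval $I\subset(0,1)$. Then $F(s)$ extends analytically to the connected open set $\mathcal U:=(\Cx\cup\{\infty\})\setminus([0,1]\setminus I)$, with $F(\infty)=\xi$. By \eqref{cost}, so does $F^\eta(s;b)$, for every pattern $\eta$ and every edge $b$.

Let $\omega^*$ be the configuration whose open edges are those parallel to $e_1$. By the Fourier transform,
\[
G(s):=\bigl((s-\cA_{\omega^*})^{-1}\Pi\one_b\bigr)(b)=\int_{[-\pi,\pi]^d}\frac{\tau(k)}{s-\tau(k)}\frac{dk}{(2\pi)^d},\qquad\tau(k):=\frac{\sin^2(k_1/2)}{\sum_i\sin^2(k_i/2)},
\]
for any edge $b$ parallel to $e_1$. Since $d\ge2$, the function $\tau$, which is continuous away from the origin, takes all values in $[0,1]$. Thus $G$ is the Stieltjes transform of a measure that charges every subinterval of $(0,1)$.

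For an integer $R\geq1$, let $\omega^R$ be obtained by planting $\omega^*$ on the edges of the cube $[-2R,2R]^d$. Let $\Bd_R$ be the set of edges of $[-R,R]^d$ parallel to $e_1$. For $b\in\Bd_R$, let $\omega^{R,b}$ be obtained from $\omega^R$ by closing $b$. Applying \eqref{sens} to this pair in both orders, we find that the corresponding fields satisfy
\begin{equation}\label{rankone}
F^R(s;b)=(1+G_{R,b}(s))F^{R,b}(s;b),\qquad|F^{R,b}(s;b)|\le(1+d_s^{-1})|F^R(s;b)|,
\end{equation}
where $G_{R,b}(s):=((s-\cA_{\omega^R})^{-1}\Pi\one_b)(b)$. By the resolvent identity,
\begin{equation}\label{Gconv}
|G_{R,b}(s)-G(s)|\le d_s^{-1}\bigl\|(\omega^R-\omega^*)(s-\cA_{\omega^*})^{-1}\Pi\one_b\bigr\|\to0\quad\text{as }R\to\infty.
\end{equation}
The convergence is uniform in $\omega$ and $b\in\Bd_R$, because $\omega^*$ is translation invariant and coincides with $\omega^R$ within distance $R-1$ of $b$.

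Consider the local averages
\[
f_R(s):=\frac1{|\Bd_R|}\sum_{b\in\Bd_R}\Ex F^R(s;b),\qquad g_R(s):=\frac1{|\Bd_R|}\sum_{b\in\Bd_R}\Ex F^{R,b}(s;b).
\]
They are analytic in $\mathcal U$ and equal $1$ at infinity. By \eqref{apriori} and \eqref{rankone}, the corresponding averages of absolute values are at most $C(1+d_s^{-1})^3$, uniformly in $R$. Lemma \ref{l:analytic}(1) then shows that $f_R$ and $g_R$ are locally uniformly bounded in $\mathcal U$, including near $I$. By Montel's theorem they converge along a subsequence to functions $f,g$ analytic in $\mathcal U$, with $g(\infty)=1$.

By \eqref{rankone} and \eqref{Gconv}, $f=(1+G)g$ outside $[0,1]$. As $g$ has only isolated zeros, $G$ extends analytically to a neighbourhood of some point of $I$. By the Stieltjes inversion formula its measure vanishes near that point, which is a contradiction. \qed

\subsection{Proof of Theorem \ref{th:upper}}\label{ss:upper}

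Fix a real $\chi\in C_0^\infty(-2,2)$ with $\chi=1$ on $[0,1]$, and let $\Phi:=\chi(\cA/\lambda)v$. Then
\[
\mu([0,\lambda])\le\|\Phi\|_\cH^2,\qquad\|\omega\Phi\|_\cH^2=(\cA\Phi,\Phi)_\cH\le2\lambda\|\Phi\|_\cH^2.
\]
We apply Corollary \ref{c:rare} to the events $\{W(b)=m\}$ of Theorem \ref{th:ext}. For every integer $n\geq1$ this gives
\[
\|W\omega\Phi\|_\cH^2\le2n^2\lambda\|\Phi\|_\cH^2+C\lambda^{-2}\sum_{m>n}m^{d+2}e^{-cm}<\infty.
\]
Let $\widetilde\Phi$ be the extension provided by Theorem \ref{th:ext}. The difference $\Phi-\widetilde\Phi$ lies in the kernel of $\cA$, whereas $\Phi$, like $v$, is orthogonal to this kernel. Hence
\[
\|\Phi\|_\cH^2\le\|\widetilde\Phi\|_\cH^2\le2C_{\rm ext}^2n^2\lambda\|\Phi\|_\cH^2+C\lambda^{-2}e^{-cn/2}.
\]
Take $n:=\lfloor(2C_{\rm ext})^{-1}\lambda^{-1/2}\rfloor$. The first term on the right is then at most $\frac12\|\Phi\|_\cH^2$, and the theorem follows. \qed

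\subsection{Existence of slow resonators}\label{ss:wires}

An open path with $n$ vertices has resistance of order $n$. If it is embedded in a grounded conductor and separated from it by closed edges, its capacitance is also of order $n$, and it resonates at $s$ of order $n^{-2}$. We fold such a path into a cube of volume comparable to $n$. The cube screens the path from the environment everywhere except at one end, so the resonance can be located explicitly.

Let $\ell$ be a large multiple of $12$, and let $\square:=\{0,\dots,\ell\}^d$. An edge with exactly one endpoint in $\square$ is called \emph{outgoing}. For $x\in\square$, let $k(x)\le d$ be the number of outgoing edges at $x$, and put $\partial\square:=\{x\in\square:k(x)\ge1\}$. A simple path is \emph{induced} if its only adjacent vertices are the consecutive ones. The following lemma is proved in Appendix \ref{ap:wire}.

\begin{lemma}\label{l:wire}
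Let $c_0:=8^{-d}$. For every $x\in\partial\square$ and every integer $n$ with $2d\le n\le c_0\ell^d$, there is an induced path $\gamma=(\gamma_1,\dots,\gamma_n)$ in $\square$, with $\gamma_1=x$, that has the following properties.
\begin{enumerate}
\item $\gamma\cap\partial\square=\{\gamma_1,\dots,\gamma_{k(x)}\}$, and $k(\gamma_i)<k(x)$ for $i\ge2$.
\item Every function $u$ with zero average on $\cK:=\square\setminus\gamma$ satisfies $\sum|u|^2\le C\ell^2\sum|\nabla u|^2$. Here the sums run over the vertices and edges of the graph induced on $\cK$, and $C$ depends only on $d$.
\end{enumerate}
\end{lemma}

We refer to $\gamma$ as a \emph{wire}. From now on $\Lambda$ is the set of edges with at least one endpoint in $\square$. We use two types of patterns on $\Lambda$. In the first, the outgoing edges are closed and all others are open. The second is obtained from the first by also closing the edges between $\gamma$ and $\cK$. We denote the planted configurations by $\omega^0,\omega^\gamma$, and their local fields by $F^0=\nabla U^0$, $F^\gamma=\nabla U^\gamma$. Define
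\[
j_y(s):=\sum_{y'\sim y,\ y'\notin\square}\bigl(U^0(y)-U^0(y')\bigr),\qquad y\in\square.
\]
These random variables vanish for $y\notin\partial\square$, and they do not depend on the choice of a wire.

The graph Laplacian $L_\gamma$ of the path has the eigenvector $\theta_i:=\cos(\pi(i-\frac12)/n)$, with eigenvalue $\alpha_n:=4\sin^2(\pi/(2n))$. We set
\[
\kappa_n:=2d-2+\alpha_n,\qquad\nu_n:=\frac{\alpha_n}{\kappa_n},\qquad\Theta(s):=\sum_{i=1}^n\theta_iU^\gamma(\gamma_i).
\]
Since $\sum_i\theta_i=0$, the quantity $\Theta$ is a linear combination of the values of $F^\gamma$ on the edges of $\gamma$, with coefficients bounded by $n$. The next statement says that, whatever the environment, $\Theta$ responds to the flux at the end of the wire as if it had a pole at $\nu_n$.

\begin{proposition}\label{p:response}
Fix $A\ge1$. Let $\gamma$ be a wire with $n\ge\ell^d/A$, let $k:=k(\gamma_1)$, and let $s\notin\R$ satisfy $A^{-1}\le|s|\ell^{2d}\le A$. If $\ell$ is sufficiently large, then
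\[
\Bigl\|\kappa_n\frac{\nu_n-s}{s}\,\Theta(s)-\sum_{i=1}^k\theta_ij_{\gamma_i}(s)\Bigr\|_\Omega\le C_A\,\ell^{-1/2}\frac{|s|}{|\im s|}\max_y\|j_y(s)\|_\Omega.
\]
\end{proposition}

\begin{proof}
We argue for a fixed $\omega$, and allow constants to depend on $A$. Put
\[
\rho:=\frac{|s|}{|\im s|},\qquad\cJ^2:=\ell^{1-d}\|j\|^2+\sum_{i=1}^k|j_{\gamma_i}|^2.
\]
Since $\|\cJ\|_\Omega\le C\max_y\|j_y\|_\Omega$, it suffices to bound the expression in question by $C\rho\ell^{-1/2}\cJ$.

Normalise $U^0$ to have zero average on $\square$, and let $u:=\one_\square U^0$. At the vertices of $\square$, equation \eqref{kirch} reads
\begin{equation}\label{cube}
(1-s)L_\square u=sj,
\end{equation}
where $L_\square\geq 0$ is the graph Laplacian of the cube. Its first non-zero eigenvalue is at least $c\ell^{-2}$. Therefore
\begin{equation}\label{ubound}
\sum_yj_y=0,\qquad\|u\|\le C\ell^2|s|\,\|j\|\le C\ell^{-3(d-1)/2}\cJ.
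\end{equation}

Normalise $U^\gamma$ to have zero average on $\cK$, and put $w:=U^\gamma-(U^0-u)$. Then $w=U^\gamma$ on $\square$, and $\nabla w\in\cG$ by Lemma \ref{l:plant}. The gradient of $U^0-u$ vanishes wherever $\omega^\gamma\ne\omega^0$. Using \eqref{kirch} for both configurations, and then \eqref{cube}, we obtain for finitely supported $\varphi$
\[
\sum_{\Bd}(\omega^\gamma-s)\nabla w\,\nabla\varphi=\sum_{\Bd}(\omega^0-s)\nabla u\,\nabla\varphi=s\sum_yj_y\varphi(y)-s\sum_{\rm outgoing}\nabla u\,\nabla\varphi.
\]
As $\sum_yj_y=0$, both sides are continuous functionals of $\nabla\varphi\in\cG$, so we may take for $\varphi$ the complex conjugate of $w$. The left-hand side becomes $Q:=\|\omega^\gamma\nabla w\|^2-s\|\nabla w\|^2$. Its imaginary part gives $|s|\|\nabla w\|^2\le\rho|Q|$, and so
\begin{equation}\label{energy}
N^2:=\|\omega^\gamma\nabla w\|^2+|s|\|\nabla w\|^2\le3\rho|Q|\le C\rho\,\ell^{-2d}\Bigl(\sum_y|j_y||w(y)|+\|u\|\|\nabla w\|\Bigr).
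\end{equation}

We claim that
\begin{equation}\label{three}
\|\nabla w\|\le C\ell^dN,\qquad\|w\|_{\ell^2(\cK)}\le C\ell N,\qquad\max_\gamma|w|\le C\ell^{d/2}N.
\end{equation}
The first bound follows from the definition of $N$, and the second from Lemma \ref{l:wire}(2). Each $\gamma_i$ with $i>k$ has a neighbour in $\cK$, so the first two bounds imply $\sum_{i>k}|w(\gamma_i)|^2\le C\ell^{2d}N^2$. Hence $|w(\gamma_i)|\le C\ell^{d/2}N$ for some $i$. The edges of $\gamma$ are open, so the oscillation of $w$ on $\gamma$ is at most $n^{1/2}N$. This gives the third bound.

By \eqref{ubound} and \eqref{three}, the bracket in \eqref{energy} is at most
\[
C\bigl(\ell^{(d+1)/2}+\ell^{d/2}+\ell^{(3-d)/2}\bigr)\cJ N.
\]
Thus $N\le C\rho\,\ell^{(1-3d)/2}\cJ$. Substituting this into \eqref{three}, and recalling that $d\ge2$, we get
\begin{equation}\label{errors}
\|u\|+\|\nabla w\|+\max_\gamma|w|+\sum_{\cK}|w|\le C\rho\bigl(\ell^{(1-d)/2}+\ell^{3/2-d}\bigr)\cJ\le C\rho\,\ell^{-1/2}\cJ.
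\end{equation}

Finally, since $\gamma$ is induced, equation \eqref{kirch} at $\gamma_i$ reads
\[
\frac{1-s}{s}(L_\gamma U^\gamma)(\gamma_i)=\sum_{y\sim\gamma_i,\ y\notin\gamma}\bigl(U^\gamma(\gamma_i)-U^\gamma(y)\bigr).
\]
Multiply by $\theta_i$ and sum over $i$. The left-hand side gives $(1-s)s^{-1}\alpha_n\Theta$. On the right-hand side, the outgoing edges contribute
\[
\sum_{i\le k}\theta_ij_{\gamma_i}+O(\|u\|+\|\nabla w\|).
\]
Every $\gamma_i$ with $k<i<n$ has exactly $2d-2$ neighbours in $\cK$, so the edges leading to $\cK$ contribute
\[
(2d-2)\Theta+O\Bigl(\max_\gamma|w|+\sum_\cK|w|\Bigr).
\]
It remains to use \eqref{errors} and the identity $(1-s)\alpha_n-(2d-2)s=\kappa_n(\nu_n-s)$.
\end{proof}

We also need to know that the environment does not screen the cube from the applied field.

\begin{lemma}\label{l:flux}
There exists $m_0$, depending only on $d$, such that for all sufficiently large $\ell$
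\[
\max_y\|j_y(-r)\|_\Omega\ge\ell^{-m_0},\qquad\ell^{-2d}\le r\le1.
\]
\end{lemma}

\begin{proof}
At $s=-r$ the fields are real, and the conductances $\omega+r$ lie in $[r,2]$. We first show that if $b$ and $b'$ are perpendicular edges with a common endpoint $y$, and $b'\notin\Lambda$, then
\begin{equation}\label{prop}
\|F^0(b')\|_\Omega\le Cr^{-2}\|F^0(b)\|_\Omega.
\end{equation}
Let $\omega^+$ and $\omega^-$ be obtained from $\omega^0$ by making $b'$ open and closed, respectively, and let $F^\pm$ be their local fields. By \eqref{sens},
\[
\nabla g:=F^--F^+=F^+(b')\,(r+\cA_{\omega^-})^{-1}\Pi\one_{b'}.
\]
Since $(r+\cA_{\omega^-})^{-1}\ge1/2$ and $\|\Pi\one_{b'}\|^2=1/d$, we have $|F^+(b')|\le2d|\nabla g(b')|$. Hence $|F^\pm(b')|\le(2d+1)|\nabla g(b')|$.

The function $g$ is the unique minimiser of $\sum(\omega^-+r)|\nabla g|^2$ among the functions with the same values at the two endpoints of $b'$. By truncation, it lies between these values. So $|g-g(y)|$ is non-negative, and it is harmonic for the conductances $\omega^-+r$ away from the endpoints of $b'$. At a vertex where it is harmonic, it is at least $r/(4d)$ times its value at any neighbour. Applying this at the two other vertices of the plaquette containing $b$ and $b'$ gives $|\nabla g(b)|\ge(r/(4d))^2|\nabla g(b')|$. Therefore
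\[
|F^\pm(b')|\le Cr^{-2}\bigl(|F^+(b)|+|F^-(b)|\bigr).
\]
On every edge $\|F^0\|_\Omega^2=p\|F^+\|_\Omega^2+(1-p)\|F^-\|_\Omega^2$, and \eqref{prop} follows.

Let $\delta:=\max_y\|j_y(-r)\|_\Omega$. If $k(y)=1$, the outgoing edge $b$ at $y$ satisfies $\|F^0(b)\|_\Omega\le\delta$. Consider the shell $\Sigma:=\{-1,\dots,\ell+1\}^d\setminus\square$, which is connected. Each of its vertices is joined to the outer endpoint of such an edge by a path in $\Sigma$ with at most $2d$ steps. A vertex of $\Sigma$ meets at most one edge of $\Lambda$. Hence two edges outside $\Lambda$ that meet at this vertex are either perpendicular, or both perpendicular to a third such edge.

It follows from at most $4d+3$ applications of \eqref{prop} that $\|F^0(b')\|_\Omega\le\ell^{m}\delta$ for all edges $b'$ of $\Sigma$. Here and below $\ell$ is large, and $m$ denotes various exponents depending only on $d$. By the maximum principle, $|F^0|$ is bounded on $\Lambda$ by the oscillation of $U^0$ on $\Sigma$. So the same estimate holds for $b'\in\Lambda$. Now \eqref{sens}, with $\omega'=\omega$ and $\omega''=\omega^0$, gives $\|F(b_0)\|_\Omega\le\ell^m\delta$ for the edge $b_0=(0,e_1)$. Since $\Ex F(b_0)=1$, the lemma is proved.
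\end{proof}

\subsection{Proof of Theorem \ref{th:lower}}\label{ss:lower}

The idea is as follows. If $\mu$ had almost no mass near zero, then $\Theta$ could not have a pole at $\nu_n$. By Proposition \ref{p:response}, the fluxes $j_y$ would then nearly vanish at $\nu_n$ for every length $n$ of the wire. Being analytic, they would be small in a whole disc, in contradiction with Lemma \ref{l:flux}.

Let $\vartheta$ be the absolute constant of Lemma \ref{l:analytic}(2). Fix an integer $K$, depending only on $d$, such that
\begin{equation}\label{K}
K\vartheta/3>5d+m_0+1,
\end{equation}
and set $r_*:=20c_0^{-2}\ell^{-2d}$ and $\lambda_\ell:=2^{K+2}r_*$. We will show that, for all sufficiently large $\ell$,
\begin{equation}\label{goal}
\mu([0,\lambda_\ell])\ge q^{|\Lambda|}e^{-2\ell}.
\end{equation}
Since $|\Lambda|\le2d(\ell+1)^d$ and $q\le1/2$, the theorem follows on taking the least $\ell$ with $\lambda_\ell\le\lambda$.

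Suppose that \eqref{goal} fails. The function
\[
\widehat F(s):=\xi+(s-\cA)^{-1}\one_{(\lambda_\ell,1]}(\cA)v
\]
is analytic for $|s|<\lambda_\ell$. By the spectral theorem and \eqref{cost}, for every pattern $\eta$ on $\Lambda$ and every edge $b$,
\[
\|F^\eta(s;b)-\widehat F^\eta(s;b)\|_\Omega\le e^{-\ell}d_s^{-1}.
\]
Define $\widehat\jmath_y$ and $\widehat\Theta$ as before, with $\widehat F$ in place of $F$. They are analytic $L^2(\Omega)$-valued functions for $|s|<\lambda_\ell$. For large $\ell$ and $|s|\ge r_*$ they satisfy
\begin{equation}\label{hat}
\|j_y(s)-\widehat\jmath_y(s)\|_\Omega+\|\Theta(s)-\widehat\Theta(s)\|_\Omega\le e^{-\ell/2}\,|s|\,d_s^{-1}.
\end{equation}

Denote
\[
M(r):=\max_y\max_{|s|\le r}\|\widehat\jmath_y(s)\|_\Omega.
\]
On the circle $|s|=\lambda_\ell/2$ we have $\|\widehat\jmath_y(s)\|_\Omega\le C\ell^{d/2}|\im s|^{-2}$, by \eqref{apriori} and \eqref{hat}. Lemma \ref{l:analytic}(1) turns this into the first of the bounds
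\begin{equation}\label{ends}
M(2^Kr_*)\le\ell^{5d},\qquad M(r_*)\ge\ell^{-m_0-1}.
\end{equation}
The second follows from Lemma \ref{l:flux} and \eqref{hat} at $s=-r_*$.

Fix $r\in[r_*,2^Kr_*]$, and let $n$ be such that $\nu_n\in[r/4,r/2]$. Since $cn^{-2}\le\nu_n\le\pi^2/(2n^2)$, we have $c\ell^d\le n\le c_0\ell^d$. For $x\in\partial\square$, take the wire with $n$ vertices that starts at $x$, and consider the analytic function
\[
H(s):=\kappa_n(\nu_n-s)\widehat\Theta(s)-s\sum_{i\le k(x)}\theta_i\,\widehat\jmath_{\gamma_i}(s).
\]
By Proposition \ref{p:response} and \eqref{hat}, on the circle $|s|=r$ we have
\[
\|H(s)\|_\Omega\le Cr\Bigl(\frac r{|\im s|}\Bigr)^2\bigl(\ell^{-1/2}M(r)+e^{-\ell/2}\bigr).
\]
In view of \eqref{ends}, the term $e^{-\ell/2}$ can be absorbed into the other one. We apply Lemma \ref{l:analytic}(1) and put $s=\nu_n$, where the term containing $\widehat\Theta$ vanishes. This yields
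\[
\Bigl\|\sum_{i\le k(x)}\theta_i\,\widehat\jmath_{\gamma_i}(\nu_n)\Bigr\|_\Omega\le C\ell^{-1/2}M(r).
\]
Here $\theta_1\ge1/2$, and $k(\gamma_i)<k(x)$ for $i\ge2$. Induction on $k(x)\in\{1,\dots,d\}$ therefore gives
\begin{equation}\label{small}
\|\widehat\jmath_x(\nu_n)\|_\Omega\le C\ell^{-1/2}M(r)\qquad\text{for all }x\in\partial\square.
\end{equation}

As $\nu_n/\nu_{n+1}=1+O(1/n)$, every point of $[r/4,r/2]$ is within distance $Cr\ell^{-d}$ of some $\nu_n$ in this interval. By the Cauchy estimate, the derivative of $\widehat\jmath_x$ is bounded there by $2M(r)/r$. Hence \eqref{small} holds, with a larger constant, on the whole interval. Lemma \ref{l:analytic}(2) now shows that, for large $\ell$,
\[
M(r/2)\le\bigl(C\ell^{-1/2}\bigr)^\vartheta M(r)\le\ell^{-\vartheta/3}M(r).
\]
Applying this $K$ times, we obtain $M(r_*)\le\ell^{-K\vartheta/3}M(2^Kr_*)$. This contradicts \eqref{K} and \eqref{ends}, and so \eqref{goal} holds. \qed

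\section{Griffiths singularity and slow relaxation}\label{s:conseq}

We now translate the above results into properties of the effective conductivity.

\begin{theorem}\label{th:griffiths}
For no $p\in(0,1)$ does $\sigma$ extend analytically to a neighbourhood of $h=0$. If $p\ne p_c$, then $\sigma\in C^\infty([0,\infty))$, and its Taylor coefficients $\sigma_k:=\sigma^{(k)}(0)/k!$ satisfy
\[
c^k(k!)^2\le(-1)^{k+1}\sigma_k\le C^k(k!)^2,\qquad k\ge2.
\]
\end{theorem}

\begin{proof}
By \eqref{rep} and the Stieltjes inversion formula, an analytic extension would force $\mu$ to vanish on some interval $(0,\lambda)$. This is excluded by Theorem \ref{th:supp}.

Let $p\ne p_c$. By Theorem \ref{th:upper}, all negative moments of $\mu$ are finite. We may thus differentiate \eqref{rep} under the integral sign up to $h=0$, which gives
\[
\sigma_k=(-1)^{k+1}\int(1-\lambda)^{k-2}\lambda^{-k-1}\,d\mu(\lambda),\qquad k\ge2.
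\]
The integral is positive and is at most
\[
C(k+1)\int_0^\infty\lambda^{-k-2}\exp(-c\lambda^{-1/2})\,d\lambda=2C(k+1)\,c^{-2k-2}(2k+1)!.
\]
For large $k$, restricting it to $[0,k^{-2}]$ and using Theorem \ref{th:lower} bounds it from below by $\frac12k^{2k}e^{-Ck}$. Stirling's formula completes the proof.
\end{proof}

For the time-dependent problem, place a unit capacitor on every edge and, in parallel, a unit resistor on every open edge. Switch on the mean field $\xi$ at time zero. The field $X(t)\in\xi+\vpot$ solves $\Gamma(\partial_tX+\omega X)=0$ with $X(0)=\xi$, and the mean current for $t>0$ is $\mathcal I(t):=\langle\omega\xi X(t)\rangle$.

\begin{corollary}
If $p\ne p_c$, then for all sufficiently large $t$
\[
\exp(-Ct^{1/3})\le\mathcal I(t)-\sigma(0)\le\exp(-ct^{1/3}).
\]
\end{corollary}

\begin{proof}
We have $X(t)=\xi-\int_0^te^{-t'\cA}v\,dt'$, and hence $\mathcal I(t)-\sigma(0)=\int\lambda^{-1}e^{-t\lambda}\,d\mu$. Split this integral at $\lambda_0:=t^{-2/3}$. The part over $(\lambda_0,1]$ is at most $C\exp(-t^{1/3})$. The part over $[0,\lambda_0]$ is at least $\exp(-t^{1/3})\mu([0,\lambda_0])$ and, by the Cauchy--Schwarz inequality, at most $C\mu([0,\lambda_0])^{1/2}$. Now apply Theorems \ref{th:upper} and \ref{th:lower}.
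\end{proof}

\appendix

\section{Construction of the wires}\label{ap:wire}

Here we prove Lemma \ref{l:wire}. We write points as $y=(y_1,y')$, where $y'\in\Z^{d-1}$. By the symmetries of the cube, we may assume that $x_1=\dots=x_k=0$ and $1\le x_i\le\ell/2$ for $i>k$, where $k=k(x)$.

The path starts at $x$ and makes the steps $e_k,\dots,e_2$ (none if $k=1$). It arrives at a point $(0,z)$ with $z\in[1,\ell/2]^{d-1}$, and then runs straight to $(2\ell/3,z)$. Enumerate the grid $z+\{0,2,\dots,2\lfloor\ell/8\rfloor\}^{d-1}$ as $z=z^1,z^2,\dots$ in such a way that consecutive points differ by $2$ in one coordinate. The path continues along the segments $[\ell/3,2\ell/3]\times\{z^m\}$, $m\ge2$, in alternating directions, passing from each segment to the next through one intermediate vertex. It has at least $(\ell/3)(\ell/8)^{d-1}\ge c_0\ell^d$ vertices, and we let $\gamma$ consist of the first $n$.

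Distinct segments are not adjacent. An intermediate vertex has exactly one odd coordinate in $y'-z$, so its only neighbours on the path are the two ends that it joins. The initial part of the path is monotone. Hence $\gamma$ is induced. The first property in the lemma is clear from the construction. We also note that $\gamma$ lies in $\{y_1\le2\ell/3,\ y_2\le3\ell/4\}$, and that it meets every line parallel to $e_1$ in a connected set.

For the second property we use a one-dimensional inequality. If $S$ is a straight lattice segment in $\square$ and $S'\subset S$ has at least $\ell/4$ vertices, then
\begin{equation}\label{segment}
\sum_S|u|^2\le C\sum_{S'}|u|^2+C\ell^2\sum_{\text{edges of }S}|\nabla u|^2.
\end{equation}
Consider the following subsets of $\cK$, where vectors are compared coordinatewise:
\[
A_0:=\{y_1>2\ell/3\},\qquad A_1:=\{y_2>3\ell/4\},\qquad A_2:=\{y_1<\ell/3,\ y'\ge z,\ y'\ne z\}.
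\]
Subtract from $u$ its average over the box $A_0$; this does not decrease $\sum_\cK|u|^2$. Let $D:=\ell^2\sum|\nabla u|^2$, with the sum taken over the edges of $\cK$. The Poincar\'e inequality for a box gives $\sum_{A_0}|u|^2\le CD$. Applying \eqref{segment} to the lines of $A_1$ parallel to $e_1$, we get $\sum_{A_1}|u|^2\le CD$. Each maximal segment of $A_2$ parallel to $e_2$ contains $\ell/4$ vertices of $A_1$, so that $\sum_{A_2}|u|^2\le CD$ as well.

Finally, consider a maximal segment of $\cK$ parallel to $e_1$. If it reaches the face $y_1=\ell$, it contains $\ell/3$ vertices of $A_0$. Otherwise it starts on the face $y_1=0$ and stops just before a vertex of $\gamma$. That vertex has $y_1\ge\ell/3$, $y'\ge z$ and $y'\ne z$, so the segment contains $\ell/3$ vertices of $A_2$. One more application of \eqref{segment} gives $\sum_\cK|u|^2\le CD$. \qed

\section{Auxiliary results on analytic functions}

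\begin{lemma}\label{l:analytic}
Let $s_0\in\R$, and let $f$ be a function with values in a Hilbert space $Y$, analytic in a neighbourhood of the disc $|s-s_0|\le r$.
\begin{enumerate}
\item If $m\geq1$ is an integer and $\|f(s)\|_Y\le M(r/|\im s|)^m$ at the non-real points of the circle $|s-s_0|=r$, then $\|f(s)\|_Y\le3^mM$ for $|s-s_0|\le r/2$.
\item There is an absolute constant $\vartheta>0$ with the following property. If $\|f\|_Y\le M$ in the disc and $\|f\|_Y\le\delta M$ on $[s_0+r/4,s_0+r/2]$, where $0<\delta\le1$, then $\|f(s)\|_Y\le\delta^\vartheta M$ for $|s-s_0|\le r/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking inner products with unit vectors and rescaling, we may assume that $f$ is scalar, $s_0=0$ and $r=1$.

For the first claim, apply the maximum principle to $(1-s^2)^mf(s)$. The factor $|1-s^2|$ equals $2|\im s|$ on the unit circle and is at least $3/4$ for $|s|\le1/2$.

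The second claim is the two-constants theorem, see \cite[Section 4.3]{Ransford}. Let $\psi$ be the continuous function on the closed unit disc that equals $1$ on $[1/4,1/2]$, vanishes on the unit circle, and is harmonic elsewhere. Since $\log|f|$ is subharmonic, $\log|f|\le\log M+\psi\log\delta$. It suffices to take $\vartheta:=\min_{|s|\le1/2}\psi(s)>0$.
\end{proof}

\end{document}
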